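# Total positivity and the global stability of KP solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regular line-soliton solutions of the KP-II equation are parametrized by the totally nonnegative Grassmannian. We prove that all of them are asymptotically stable under localized perturbations of arbitrary size. Uniformly in the plane, the perturbed solution returns locally to the original web up to bounded phase shifts, which we compute. We also prove Miles's prediction that a V-shaped wave develops a Mach stem.

## 1. Introduction

We study the KP-II equation
$$4u_t=u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy},\qquad \partial_x^{-1}=\int_{-\infty}^x. \tag{1}$$
Write $P=(x,y,t)$ and $\theta(z)=\theta(z;P)=zx+z^2y+z^3t$. Fix real numbers $\kappa_1<\dots<\kappa_n$, not necessarily generic, and put $\theta_j=\theta(\kappa_j)$. Let $A$ be a *totally nonnegative* $k\times n$ matrix: it has rank $k$ and all its maximal minors $\Delta_I$ are nonnegative. Let $E=(\kappa_j^{m-1}e^{\theta_j})_{m\le k,\,j\le n}$, with maximal minors $E_I$. The corresponding soliton is
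$$u_A=2\partial_x^2\log\tau_A,\qquad \tau_A=\det(EA^T)=\sum_I\Delta_IE_I .$$
For $h\in\mathbb R^n$ put $Ae^h=A\operatorname{diag}(e^{h_j})$. Then $u_{Ae^h}$ is the same web with shifted phases.

Kodama and Williams [KW] classified the patterns of $u_A$ for large $t$. Their physical relevance depends on whether they survive perturbation and emerge from other initial data.

**Previous results.**

- For a single line soliton, nonlinear stability under small perturbations is due to Mizumachi and Tzvetkov [MT] on $\mathbb R\times\mathbb T$ and to Mizumachi [M1, M2] on $\mathbb R^2$. See also [P].
- Mizumachi proved linear stability of elastic 2-solitons [M3] and spectral stability of Y-solitons [M4].
- Wu [W] proved Lyapunov stability in $L^\infty$ under small perturbations, when all $\Delta_I>0$.
- On the zero background, Chen [C] proved scattering for large localized data.
- Mach reflection was predicted by Miles [Mi]. It is supported by numerics and experiments [K] and by modulation theory [RHB].

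To our knowledge, nonlinear asymptotic stability was open for every web other than a single line, and for large perturbations it was open even for a single line.

**New results.** Call a function on $\mathbb R^2$ *admissible* if it is smooth and bounded, and it and each of its derivatives is $O(e^{\delta x+C|y|})$ for some $\delta,C>0$. A *classical solution* is a smooth solution that is admissible uniformly on compact time intervals. Put
$$\sigma=-\frac y{3t},\qquad \lambda=\frac x{3t}-\sigma^2,\qquad\text{so that}\quad \theta(\sigma+\zeta)=\theta(\sigma)+t(\zeta^3+3\lambda\zeta). \tag{2}$$
For $\lambda<0$ the critical points $z_\pm=\sigma\pm\sqrt{-\lambda}$ of $\theta$ are real. These quantities depend only on the velocity $(x/t,y/t)$. The lines $\theta'(\kappa_j)=0$ cut the set of velocities with $\lambda<0$ into open *chambers*.

Let $\mathbb B_R(P)$ denote a ball in $\mathbb R^3$, let $\langle p\rangle=(1+|p|^2)^{1/2}$, and let $\|g\|_W=\sum_{j\in\mathbb Z^2}\sup_{j+[0,1]^2}|g|$.

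**Theorem 1.** *Let $A$ be totally nonnegative, and let $g\in C_c^\infty(\mathbb R^2)$ be real and of any size. There is a unique classical solution $u$ on $t\ge0$ with $u=u_A+g$ at $t=0$. It has the following properties.*

*(a) Stability. For all $P$ with $t\ge2$, and a constant independent of $g$,*
$$\|u-u_A\|_{L^2(\mathbb B_1(P))}\le C\|g\|_W .$$

*(b) Asymptotic stability. There is $H$ such that for every $R$,*
$$\lim_{t\to\infty}\ \sup_{(x,y)\in\mathbb R^2}\ \min_{|h|\le H}\|u-u_{Ae^h}\|_{L^\infty(\mathbb B_R(P))}=0 .$$
*With $L^2$ in place of $L^\infty$, both $H$ and the convergence are uniform over all $g$ with $|g(p)|\le M\langle p\rangle^{-3}$, for any given $M$.*

*(c) Final state. For velocities in a compact subset of a chamber and large $t$, we have $|u-u_{A(1-S)}|\le Ce^{-ct}$. Here*
$$S_{il}=\int_{\mathbb R^2}\psi_l^*\,g\,\Psi_i\quad\text{if }\kappa_i<z_-\text{ and }\kappa_l>z_+,\qquad S_{il}=0\quad\text{otherwise}.$$
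*The Jost functions $\psi_i,\psi_l^*$ are defined in §2 and taken at $t=0$. The function $\Psi_i$ is the exponentially bounded solution of $\Psi_y=\Psi_{xx}+(u_A+g)\Psi$ that equals $\psi_i$ for $y\ll0$.*

*(d) Radiation. If $\lambda>0$, $t\ge1$ and $|y|\le Mt$, then $|u-u_A|\le C_{g,M}\,t^{-1}(1+\lambda^{-3/2})$.*

Thus no localized perturbation creates or destroys a soliton. The large-time patterns of [KW] are the patterns of all these solutions.

For the second theorem, let $\nu>0$, $\nu\ne1$, and consider the V-shaped wave
$$u_0=2\operatorname{sech}^2\bigl(x+2\nu\,\varkappa(y)\bigr)+g,$$
where $\varkappa$ is smooth, $\varkappa(y)=|y|$ for $|y|\ge1$, and $g\in C_c^\infty$. Let $\kappa_1<\dots<\kappa_4$ be the numbers $\pm1\pm\nu$, and let
$$A=\begin{pmatrix}1&c_1&0&0\\0&1&1&c_2\end{pmatrix}\ \ (\nu<1),\qquad A=\begin{pmatrix}1&c_1&0&0\\0&0&1&c_2\end{pmatrix}\ \ (\nu>1).$$
The web $u_A$ has four unbounded solitons. Choose $c_1,c_2>0$ so that two of them are the arms of the V at $t=0$. The other two are the *reflected waves*, of type $[1,2]$ for $y\gg0$ and $[3,4]$ for $y\ll0$. They are absent from $u_0$.

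Let $u$ be the solution with data $u_0$ given by Theorem QR below. It is the limit of the classical solutions with compactly supported cutoffs of $u_0$ as data.

**Theorem 2.** *There is $H$ such that, for every $R$,*
$$\min_{|h|\le H}\|u-u_{Ae^h}\|_{L^2(\mathbb B_R(P))}\to0\quad\text{as }t\to\infty,$$
*uniformly for velocities in a given compact subset of $\mathcal U=\{\lambda<0,\ \kappa_1<z_-<\kappa_3,\ \kappa_2<z_+<\kappa_4\}$. The constant $H$ may depend on this subset.*

For $\nu<1$, the region $\mathcal U$ contains the whole segment $x=-(1+\nu)^2t$, $|y|\le(1-\nu)t$. This is the Mach stem, a $[1,4]$-soliton of amplitude $2(1+\nu)^2$, together with its two Y-junctions. So Miles's amplification factor $(1+\nu)^2$ holds, and it approaches $4$ as $\nu\uparrow1$. For $\nu>1$, the region $\mathcal U$ contains the X-crossing of regular reflection. We do not treat $\nu=1$ or general collections of half-line solitons.

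**Method.** We start from the representation of KP-II solutions as expectations over the Airy line ensemble, due to Quastel and Rodriguez [QR]. They also use probability to bound a scattering determinant from below on the zero background. We compute the correlation kernel of the ensemble tilted by an arbitrary soliton (§3). Its individual terms can be exponentially large in $t$, but total positivity forces them to cancel (§§4–5). Jensen's inequality then replaces any smallness assumption.

## 2. Jost functions

Let $L\subset\mathbb R^n$ be the row space of $A$. Put $\mu_I=\Delta_IE_I/\tau_A$ and $\pi_I(z)=\prod_{i\in I}(z-\kappa_i)$. The $\mu_I$ are probabilities, and their derivatives are bounded uniformly in $A$. Since $u_A/2$ is the variance of $\sum_{i\in I}\kappa_i$, the function $u_A$ is nonnegative and admissible. Define
$$\psi(z)=e^{\theta(z)}\sum_I\mu_I\pi_I(z),\qquad \psi^*(w)=e^{-\theta(w)}\sum_I\frac{\mu_I}{\pi_I(w)},\qquad \Omega(w,z)=\frac{e^{\theta(z)-\theta(w)}}{z-w}\sum_I\mu_I\frac{\pi_I(z)}{\pi_I(w)} .$$
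The functions $\psi$ and $\psi^*$ solve the Lax pair of $u_A$ and its adjoint [D]. In particular $\psi_y=\psi_{xx}+u_A\psi$. Put
$$\psi_l=\psi(\kappa_l),\quad \psi_i^*=\operatorname{Res}_{\kappa_i}\psi^*,\quad \Omega_i(z)=\operatorname{Res}_{w=\kappa_i}\Omega(w,z),\quad \Omega_{il}=\Omega_i(\kappa_l).$$
Then $|\psi_l|\le Ce^{\theta_l}$, $|\psi_i^*|\le Ce^{-\theta_i}$ and $|\Omega_{il}|\le Ce^{\theta_l-\theta_i}$.

With $F_m=\sum_jA_{mj}e^{\theta_j}/(w-\kappa_j)$, the Cauchy–Binet formula gives
$$(z-w)\Omega=\frac{\operatorname{Wr}(F_1,\dots,F_k,e^{\theta(z)})}{\operatorname{Wr}(F_1,\dots,F_k,e^{\theta(w)})}.$$
Jacobi's Wronskian identity yields the first of the following relations, and the Lax pair then yields the other two:
$$\Omega_x=\psi\psi^*,\quad \Omega_y=\psi_x\psi^*-\psi\psi_x^*,\quad \Omega_t=\psi_{xx}\psi^*-\psi_x\psi_x^*+\psi\psi_{xx}^*+\tfrac32u_A\psi\psi^*. \tag{3}$$
The Wronskian formula also shows that $\sum_lA_{ml}\Omega(w,\kappa_l)=0$.

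Let $e(z)=e^{\theta(z)}(1,\dots,z^{k-1})^T$. Then $\tau_A\Omega_i(z)$ is the first variation of $\tau_A$ when $e(z)$ is added to column $i$ of $E$. Hence $(\Omega_i(z))_i=A^T(EA^T)^{-1}e(z)$, and the matrix $(\Omega_{il})$ is a projection onto $L$. Together with (3) this gives, complexifying where necessary,
$$(\psi_i^*)_i,\ (\Omega_i(z))_i\in L,\qquad (\psi_l)_l,\ (\Omega(w,\kappa_l))_l\in L^\perp. \tag{4}$$

We write $p=(\xi,s)$ and $q=(\xi',s')$ for points of the plane $t=0$. Partial fractions, first in $w$ and then in $z$, give
$$\psi(w;p)\,\Omega(w,z;P)\,\psi^*(z;q)=e^{\theta(z;P-q)-\theta(w;P-p)}\Bigl[\frac1{z-w}\Bigl(1+\sum_l\frac{r_l}{z-\kappa_l}\Bigr)+\sum_{i,l}\frac{r_{il}}{(w-\kappa_i)(z-\kappa_l)}\Bigr]. \tag{5}$$
The coefficients $r_l,r_{il}$ are polynomials in the $\mu_I$ at $p,q,P$, so they are uniformly bounded.

## 3. A determinant formula around any soliton

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble [CH]. For $t>0$ put
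$$\mathcal F_P(f)=\sum_i\int f\Bigl(x+(3t)^{1/3}\mathcal A_i\bigl((3t)^{-2/3}s\bigr)-\frac{(s-y)^2}{3t},\,s\Bigr)ds,\qquad Z[f](P)=\mathbb E\,e^{\mathcal F_P(f)}.$$

**Theorem QR** ([QR, §1.1]; their $(\phi,r,x,t)$ is our $(-u,-x,y,3t)$). *Let $f$ be admissible. Then $0<Z[f]<\infty$. The function $2\partial_x^2\log Z[f]$ solves (1) pointwise for $t>0$ and tends to $f$ in distributions as $t\downarrow0$. Every classical solution $u$ with initial data $f$ satisfies $\log Z[f]=\frac12\partial_x^{-2}u$.*

All contour integrals below are oriented upwards and include the factor $1/2\pi i$. Let $\mathcal C_+(a)=a+e^{\pm i\pi/3}\mathbb R_+$ and $\mathcal C_-(b)=b+e^{\pm2i\pi/3}\mathbb R_+$. For $b<\kappa_1$ and $a>\kappa_n$ define
$$N_P(p,q)=\int_{\mathcal C_-(b)}\!dw\int_{\mathcal C_+(a)}\!dz\ \psi(w;p)\,\Omega(w,z;P)\,\psi^*(z;q),$$
$$G(p,q)=1_{s>s'}\int_{a+i\mathbb R}\psi(w;p)\psi^*(w;q)\,dw,\qquad K_P=N_P-G,\qquad \rho_P(p)=N_P(p,p).$$
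By (4), *any of these contours can be moved across all the poles $\kappa_j$ at once without producing a residue.* Also by (4), $G\to\delta(\xi-\xi')$ as $s\downarrow s'$. So $G$ is the heat kernel with potential $u_A$ (compare [BPP]), and it has Gaussian bounds. By (3), $\partial_xN_P=\Phi\otimes\Phi^*$, where
$$\Phi(p;P)=\int_{\mathcal C_-(b)}\psi(w;p)\psi^*(w;P)\,dw,\qquad \Phi^*(q;P)=\int_{\mathcal C_+(a)}\psi(z;P)\psi^*(z;q)\,dz .$$

Let $\sigma_p,\lambda_p$ be the values of $\sigma,\lambda$ at $P-p$. Put $X=-(3t)^{2/3}\lambda_p$ and $\Gamma(p)=\theta(\sigma_p;P-p)$. A tilde denotes the conjugation $\tilde K(p,q)=e^{\Gamma(p)}K(p,q)e^{-\Gamma(q)}$, and a superscript $0$ refers to the zero background. For $3t=1$ and $y=0$ we have $X=\xi+s^2-x$ and
$$\tilde K^0(p,q)=\int_{\mathbb R}(1_{r>0}-1_{s>s'})\,e^{r(s-s')}\operatorname{Ai}(X+r)\operatorname{Ai}(X'+r)\,dr. \tag{6}$$
This is the correlation kernel of the ensemble. The Airy transform is unitary and $\operatorname{Ai}(X)^2\le C|X|^{-1/2}$. Hence, for all $P$ by scaling,
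$$\int|\tilde K^0(p,q)|^2\,d\xi'\le C|s-s'|^{-1/2}, \tag{7}$$
and likewise for the integral in $\xi$.

Operators act on $L^2(B)$, where $B$ is a square centered at $0$ and containing $\operatorname{supp}g$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms. We use standard properties of $\det_2$ from [S].

**Proposition 3.** *For $g\in C_c^\infty$ let $\mathsf T=(1-gG)^{-1}g$. Then*
$$e^{\phi[g](P)}:=\frac{Z[u_A+g]}{Z[u_A]}={\det}_2(1+gK_P)\,e^{\int g\rho_P}=\det(1+\mathsf TN_P).$$

*Proof.* The last equality follows from $1+gK_P=(1-gG)(1+\mathsf TN_P)$, because $gG$ is a Hilbert–Schmidt Volterra operator. For the other equality, scaling and translation reduce us to $3t=1$ and $y=0$. Put $f=u_A|_{t=0}$ and $K=K_P$. Then $0\le f\le C\min(1,e^{\delta\xi+C|s|})$ for some $0<\delta<1$, and $f$ decays exponentially in $|\xi|$ for bounded $s$.

*Step 1: $K+K^0fK=K^0$.* Fix $q$ and regard $\Psi=\tilde K(\cdot,q)$ as a function of $(X,s)$. Straighten the $z$-contour to a vertical line $\operatorname{Re}z=a$ with $a$ large.

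For $s\gg0$, move the $w$-contour to $\operatorname{Re}w=a+1$. The residue at $w=z$ cancels $G$. For $s\ll0$, leave the contour in place. By (5), for $\mp s\gg0$ the function $\Psi$ is then an absolutely convergent superposition, with bounded coefficients, of the functions
$$\int_{\pm r>0}e^{r(s-\zeta)}\operatorname{Ai}(X+r)\,dr,\qquad |\operatorname{Re}\zeta|\le a .$$
Hence, for large $|s|$,
$$\|\Psi(\cdot,s)\|_{L^2}\le C,\qquad |\Psi|\le C\min(1,e^{-X}). \tag{8}$$

For bounded $s$, move the $w$-contour to a line $\operatorname{Re}w=b$ with $s-b\asymp\langle\xi\rangle^{-1}$, at distance at least $c\langle\xi\rangle^{-1}$ from the poles. After conjugation the integral is polynomially bounded. The residues have the form $\sum_{\kappa_i<b}\beta_i\psi_i(p)=-\sum_{\kappa_i>b}\beta_i\psi_i(p)$ with $\beta\in L$, so they are $O(e^{b\xi})$ for both signs of $\xi$. Thus $\Psi$ is polynomially bounded apart from the singularity of $G$. It follows that $f\Psi\in L^1_sL^2_X$ and $\sqrt f\,\Psi\in L^2$.

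The function $U=\Psi+\tilde K^0f\Psi-\tilde K^0(\cdot,q)$ solves $U_s=U_{XX}-XU$ and is tempered in $X$. Its Airy transform therefore has the form $e^{rs}\hat U(r)$. By (8), and since (6) is a contraction on $L^2_X$ for fixed $s,s'$, this transform stays bounded in $L^2$ as $s\to\pm\infty$. Hence $U=0$.

*Step 2: invertibility.* Let $Y=\sqrt f\tilde K^0\sqrt f$ on $L^2(\mathbb R^2)$. The part $r<-\ell$ of (6) contributes operator norm at most $\|f\|_\infty/\ell$. The part $r>-\ell$ contributes Hilbert–Schmidt norm at most
$$\iint f\int_{-\ell}^\infty\operatorname{Ai}(X+r)^2\,dr\,d\xi\,ds\le C_\ell e^{\delta x}.$$
So $Y$ is compact, and $\|Y\|<1$ at some $x=x_0$.

From now on use the conjugation belonging to $x_0$ for every $x$. This only introduces factors $e^{\pm(x-x_0)s}$, which are absorbed by the Gaussian decay of $f$ in $s$ at fixed $X$. Now $Y(x)-Y(x_0)$ is the integral of an entire family of rank-one operators. By the analytic Fredholm theorem, $1+Y(x)$ is invertible off a discrete set. By continuity it suffices to treat such $x$.

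*Step 3: truncation.* Let $f_R=f1_{|p|<R}$. For bounded $V$ of compact support, expanding $Z[V]$ in moments gives the Fredholm series of $VK^0$, whose sum is $\det_2(1+VK^0)e^{\int V\rho^0}$. The multiplication formula for $\det_2$ gives
$$\frac{Z[f_R+g]}{Z[f_R]}={\det}_2(1+gK^R)\exp\Bigl(\int g\rho^0-\operatorname{tr}g(K^0-K^R)\Bigr),$$
where
$$\tilde K^0-\tilde K^R=\tilde K^0\sqrt{f_R}\,\bigl(1+\sqrt{f_R}\tilde K^0\sqrt{f_R}\bigr)^{-1}\sqrt{f_R}\,\tilde K^0 .$$
The operators $1_B\tilde K^0\sqrt f$ and $\sqrt f\tilde K^01_B$ are Hilbert–Schmidt, by (7) and the bound (8) for $K^0$ in either variable. The inverse converges in norm to $(1+Y)^{-1}$. So $K^0-K^R$ converges in trace norm on $L^2(B)$, and by Step 1 its limit is $K^0-K$.

Finally, $g(G-G^0)$ is then trace class and Volterra, so its trace is zero. The exponent therefore tends to $\int g\rho_P$. Monotone convergence on the left completes the proof. ∎

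Let $\mathbb E_P$ be expectation with density $e^{\mathcal F_P(u_A)}/Z[u_A]$. Then $\phi[g]=\log\mathbb E_Pe^{\mathcal F_P(g)}$. Differentiating at $g=0$ gives $\mathbb E_P\mathcal F_P(g)=\int g\rho_P$, so $\rho_P\ge0$. By Hölder's and Jensen's inequalities,
$$\Lambda[g]:=\phi[g]-\int g\rho_P=\log{\det}_2(1+gK_P)\quad\text{is convex in }g\text{ and nonnegative.} \tag{9}$$

## 4. The total positivity estimate

In this section $L$ is the row space of any $Ae^h$. Let $\mathcal I_-$ and $\mathcal I_+$ be disjoint initial and final segments of $\{1,\dots,n\}$. Let $(\theta_j)$ be a real vector that, up to an additive error $D$, increases on $\mathcal I_-$, decreases on the remaining middle indices, and increases on $\mathcal I_+$. Define
$$\mathsf m_-=\sup\Bigl\{\Bigl|\sum_{\mathcal I_-}\alpha_j\beta_j\Bigr|:|\alpha_j|\le1,\ |\beta_j|\le e^{-\theta_j}\Bigr\},\qquad \mathsf m_+=\sup\Bigl\{\Bigl|\sum_{\mathcal I_+}\alpha_j\beta_j\Bigr|:|\alpha_j|\le e^{\theta_j},\ |\beta_j|\le1\Bigr\},$$
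where $\alpha\in L^\perp$ and $\beta\in L$.

**Lemma 4.** *The following hold with constants depending only on $A$ and $D$.*

*(i) $\mathsf m_-\mathsf m_+\le C$.*

*(ii) If $\Pi$ is a projection onto $L$ with $|\Pi_{il}|\le De^{\theta_l-\theta_i}$, then*
$$\Bigl|\sum_{i\in\mathcal I_-,\,l\in\mathcal I_+}\alpha_i\Pi_{il}\beta_l\Bigr|\le C|\alpha||\beta|\qquad(\alpha\in L^\perp,\ \beta\in L).$$

*Proof.* Call a nonzero vector of a subspace *elementary* if its support is minimal. We first recall a known property of positroids (see [ARW], and compare [KW, §9]).

*If elementary vectors $\alpha\in L^\perp$ and $\beta\in L$ have disjoint supports, then no pair $c,c'\in\operatorname{supp}\alpha$ interlaces a pair $d,d'\in\operatorname{supp}\beta$.*

Indeed, the columns outside $\operatorname{supp}\beta$ span a hyperplane. Extend the circuit $\operatorname{supp}\alpha$ to a set $J$ of $k$ columns spanning it, and put $J'=J\setminus\{c,c'\}$. Then $\Delta_J=0$, while exchanging $c$ or $c'$ for $d$ or $d'$ gives a basis. If the pairs interlace, the Plücker relation gives the contradiction
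$$0=\Delta_{J'cc'}\Delta_{J'dd'}=\Delta_{J'cd}\Delta_{J'c'd'}+\Delta_{J'cd'}\Delta_{J'c'd}>0 .$$

(i) Every vector of a subspace is a sum of at most $n$ elementary vectors, each dominated by it entrywise in absolute value [R]. So it suffices to consider elementary pairs $(\alpha,\beta)$ for $\mathsf m_-$ and $(\alpha',\beta')$ for $\mathsf m_+$, with both sums nonzero.

By orthogonality, $\operatorname{supp}\alpha\cap\operatorname{supp}\beta$ contains some $i\in\mathcal I_-$ and some $i'\notin\mathcal I_-$. Likewise $\operatorname{supp}\alpha'\cap\operatorname{supp}\beta'$ contains some $l\notin\mathcal I_+$ and some $l'\in\mathcal I_+$.

The vectors $\alpha,\beta,\alpha',\beta'$ equal $c_1e^{-h},c_2e^{h},c_3e^{-h},c_4e^{h}$ times vectors from a finite list depending only on $A$. So every nonzero $|\alpha_j\beta_j|$ is comparable to $|c_1c_2|$, and similarly for the three other pairings of an $\alpha$ with a $\beta$. We must bound $|c_1c_2c_3c_4|$.

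If $l\le i$, this product is at most $C|\alpha_i\beta_i\alpha'_l\beta'_l|\le Ce^{\theta_l-\theta_i}\le Ce^D$. The cases $i'\le l$ and $l'\le i'$ are the same, using the indices $i',l$ and $i',l'$ respectively.

Otherwise $i<l<i'<l'$. By the positroid property, the supports of $\alpha$ and $\beta'$ meet at some $j$. Then $|c_1c_4|\le C|\alpha_j\beta'_j|\le C$. The supports of $\alpha'$ and $\beta$ also meet, so $|c_2c_3|\le C$.

(ii) Denote the sum by $\Sigma(\Pi)$, and take $|\alpha|=|\beta|=1$. If $\Pi$ and $\Pi'$ both satisfy the hypothesis, then $\Pi-\Pi'=\Pi(1-\Pi')$. Column $j$ of $\Pi$ lies in $L$ and has entries $O(e^{\theta_j-\theta_i})$. Row $j$ of $1-\Pi'$ lies in $L^\perp$ and has entries $O(e^{\theta_l-\theta_j})$. So (i) gives $|\Sigma(\Pi)-\Sigma(\Pi')|\le C$.

For $0\le\varsigma\le1$ let $I$ maximize $\Delta_I\exp(\varsigma\sum_{I}\theta_j)$, where the minors are those of $Ae^h$. Let $\Pi^I$ be the projection onto $L$ along the coordinates outside $I$. By Cramer's rule, $|\Pi^I_{il}|\le e^{\varsigma(\theta_l-\theta_i)}$. In particular $\Sigma(\Pi^I)$ is bounded at $\varsigma=0$.

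The maximizer changes at most $\binom nk$ times as $\varsigma$ increases. The comparison above, applied to $\varsigma\theta$, bounds the effect of each change. One last comparison at $\varsigma=1$ bounds $\Sigma(\Pi)$. ∎

## 5. Uniform bounds on the kernel

Fix $B$ and $t_0>0$. Take any sufficiently large $C_0$, and then any sufficiently large $C_1,C_2$. Divide $\{t\ge t_0\}$ into four zones:

- **I:** $|\sigma|>C_0$.
- **II:** $|\sigma|\le C_0$ and $\lambda<-C_1$.
- **III:** $|\sigma|\le C_0$ and $\lambda>C_2t^{-2/3}$.
- **IV:** the remaining points.

In zones I and III, norms are taken after conjugation by $e^\Gamma$. Derivatives are always taken before conjugating. Put $\mathcal E=\|\partial_xN_P\|_1+\|\partial_x^2N_P\|_1$ and $\lambda_\pm=\max(\pm\lambda,0)$.

**Proposition 5.** *Uniformly for $t\ge t_0$ and over all backgrounds $Ae^h$,*
$$\|K_P\|_2\le C,\qquad \mathcal E\le C,\qquad \rho_P(0)\le C(1+\lambda_+^{1/2}).$$
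*In zones I, II and III, respectively, $\mathcal E$ is at most $Ct^{-2/3}$, $Ce^{-ct|\lambda|}$ and $Ct^{-1}(1+\lambda^{-3/2})$.*

*Proof.* By scaling, take $t_0=1$. The Gaussian bound gives $\|G\|_2\le C$ before conjugation.

**Zone I.** Move all contours to the same side of the poles as $\sigma$, keeping $w$ to the left of $z$. Write each factor $1/(\,\cdot-\kappa_l)$ in (5) as a Laplace integral. After conjugation it becomes an operator $J_l$ of convolution, in $\xi$ or $\xi'$, with a one-sided exponential of rate at least $1$. With $\varphi=(3t)^{-1/3}\operatorname{Ai}(X)$ we obtain
$$\tilde K_P=\tilde K^0+\sum r_l\,J_l\tilde K^0+\sum r_{il}\,J_i\varphi(p)\,J_l\varphi(q).$$
Now (7) and Young's inequality bound $\|\tilde K_P\|_2$. The bound on $\rho_P$ follows from $\rho^0(p)\le C(1+(\lambda_p)_+^{1/2})$ and the Cauchy–Schwarz inequality in (6) at $s=s'$.

The same expansion shows that $e^\Gamma\Phi$ and $e^{-\Gamma}\Phi^*$ are $O(t^{-1/3}\langle X\rangle^{-1/4})$. It also shows that $e^\Gamma(\partial_x+\sigma)\Phi$ and $e^{-\Gamma}(\partial_x-\sigma)\Phi^*$ are $O(t^{-1/3}\langle X\rangle^{1/4})$.

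We have $|\partial_sX|\asymp|\sigma|t^{-1/3}$ on $B$. So the image of Lebesgue measure under $X$ has density at most $C/|\mathcal X|$ on the interval $\mathcal X=X(B)$. Every interval satisfies $\int_{\mathcal X}\langle X\rangle^{1/2}\int_{\mathcal X}\langle X\rangle^{-1/2}\le C|\mathcal X|^2$. Hence $\mathcal E\le Ct^{-2/3}$.

**Zone II.** For $a=\sigma+d$ and $z=a+\varrho e^{\pm i\pi/3}$, formula (2) gives
$$\operatorname{Re}\theta(z)=\theta(a)+\tfrac12\theta'(a)\varrho-\tfrac32td\varrho^2-t\varrho^3. \tag{10}$$
The mirror formula holds for $-\theta$ on $\mathcal C_-(b)$, where $b=\sigma-d$. Take $d=C_0+\max|\kappa_j|+1$ and $C_1\ge d^2$. Then $\theta'(a)\le0$ and $\theta(a)-\theta(b)\le-ct|\lambda|$. So $N_P$ and all its derivatives are $O(e^{-ct|\lambda|})$.

**Zone III.** Put $\omega=\sqrt\lambda$ and $\epsilon=(t\omega)^{-1/2}$, so that $\epsilon\le\min(1,\omega)$. For $q\in B$, the saddle point $z_q=\sigma_q+i\sqrt{\lambda_q}$ lies within $\min(1,\omega)/100$ of $\sigma+i\omega$ when $C_2$ is large.

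In the upper half-plane, let the $z$-contour run horizontally from $-\infty$ to $z_q-\frac12\omega e^{i\pi/3}$, and then in the direction $e^{i\pi/3}$. For $w$, take the contour built in the same way from $z_p$ and reflect it in the line $\operatorname{Re}w=\sigma_p$. Use the complex conjugates in the lower half-plane. On these contours (2) gives
$$|e^{\theta(z;P-q)}|\le e^{\Gamma(q)-c|z-z_q|^2/\epsilon^2},\qquad |e^{-\theta(w;P-p)}|\le e^{-\Gamma(p)-c|w-z_p|^2/\epsilon^2}, \tag{11}$$
with conjugate saddle points in the lower half-plane.

The contours cross transversally at a point $z_*=\sigma_*+i\omega_*$ and at $\bar z_*$, and $\sigma_*$ is bounded. In deforming to them, the residues at the $\kappa_j$ cancel. The pole $z=w$ contributes
$$\int_{\bar z_*}^{z_*}\psi(w;p)\psi^*(w;q)\,dw, \tag{12}$$
along a path passing to the right of all poles. By (5) and (11), the remaining double integral is $O(\epsilon(1+\omega^{-1})+\epsilon^2\omega^{-2})=O(1)$ after conjugation.

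Subtract $G$ from (12), and move the path to the line $w=\sigma_*+i\eta$. The range of integration becomes $|\eta|>\omega_*$ if $s>s'$, and $|\eta|<\omega_*$ if $s\le s'$. By (11),
$$e^{\Gamma(p)-\Gamma(q)}\le|e^{-\theta(z_*;p-q)}|\le Ce^{\omega_*^2(s-s')}.$$
Residues occur only when $s\le s'$, so they are bounded after conjugation. What remains is a bounded multiple of
$$\int m(\eta)e^{i\eta\Xi}\Bigl(1+\sum_l\frac{r_l}{\sigma_*-\kappa_l+i\eta}\Bigr)d\eta,\qquad \Xi=\xi-\xi'+2\sigma_*(s-s').$$
Here $m=e^{-|\eta^2-\omega_*^2||s-s'|}$ on the range of integration, and $m=0$ elsewhere.

The function $m$ is even and has variation at most $4$. The integrals $\int_{-\ell}^\ell e^{i\eta\Xi}(d+i\eta)^{-1}d\eta$ are bounded uniformly in $\ell,\Xi$ and $d\ne0$. So the terms containing $r_l$ are bounded, the case $d=0$ following by a limit. The leading term is at most $C\min(|s-s'|^{-1/2},|\Xi|^{-1})$. Thus
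$$|\tilde K_P(p,q)|\le C\bigl(|s-s'|^{1/2}+|\xi-\xi'|\bigr)^{-1},$$
which is square integrable on $B\times B$. On the diagonal the same computation gives $\rho_P\le C(1+\omega)$.

Finally, by (11), $e^\Gamma\Phi$ and $e^{-\Gamma}\Phi^*$ are $O(\epsilon(1+\omega^{-1}))$. An $x$-derivative costs a factor $C(1+\omega)$. This gives $\mathcal E\le Ct^{-1}(1+\omega^{-3})$.

**Zone IV.** Put $d_0=\lambda_-^{1/2}$ and $\epsilon=\min(t^{-1/3},(td_0)^{-1/2})$. Choose $d\in[d_0+\epsilon,d_0+2\epsilon]$ so that $a=\sigma+d$ and $b=\sigma-d$ are at distance at least $c\epsilon$ from every $\kappa_j$.

We have $td\ge\epsilon^{-2}$, and $\theta'=O(1/\epsilon)$ within distance $O(\epsilon)$ of $a$ and $b$. So (10) gives
$$|e^{\theta(z)}|\le Ce^{\theta(a)-(\varrho/\epsilon)^2-\varrho^3}\quad\text{on }\mathcal C_+(a), \tag{13}$$
and similarly for $e^{-\theta(w)}$ on $\mathcal C_-(b)$.

Let $\mathcal I_-=\{i:\kappa_i<b\}$ and $\mathcal I_+=\{l:\kappa_l>a\}$. The cubic $\theta$ increases on $(-\infty,b]$ and on $[a,\infty)$, and it decreases on $[b,a]$ up to $O(1)$. So Lemma 4 applies. By orthogonality, the sums defining $\mathsf m_\pm$ may be taken over the complementary indices. This gives $\mathsf m_-\le Ce^{-\theta(a)}$ and $\mathsf m_+\le Ce^{\theta(b)}$. Define $\gamma$ by the first equation below. Lemma 4(i) then gives the second:
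$$e^{-\gamma}=\mathsf m_-+e^{-\theta(b)},\qquad \mathsf m_++e^{\theta(a)}\le Ce^\gamma. \tag{14}$$

Moving the contours to $\mathcal C_-(b)$ and $\mathcal C_+(a)$ gives
$$\begin{aligned}N_P={}&\iint\psi(w;p)\Omega(w,z)\psi^*(z;q)-\sum_{\mathcal I_-}\psi_i(p)\int\Omega_i(z)\psi^*(z;q)\\&+\sum_{\mathcal I_+}\psi_l^*(q)\int\psi(w;p)\Omega(w,\kappa_l)-\sum_{\mathcal I_-\times\mathcal I_+}\psi_i(p)\,\Omega_{il}\,\psi_l^*(q).\end{aligned} \tag{15}$$
Each integration gains a factor $\epsilon$, and each simple pole costs at most $C/\epsilon$. By (4), (5) and (13), the first three terms are
$$O(e^{\theta(a)-\theta(b)}),\qquad O(\mathsf m_-e^{\theta(a)}),\qquad O(\mathsf m_+e^{-\theta(b)}). \tag{16}$$
All three are bounded. The fourth term is bounded by Lemma 4(ii).

In the same way,
$$\Phi=\int_{\mathcal C_-(b)}\psi(w;p)\psi^*(w;P)\,dw-\sum_{\mathcal I_-}\psi_i(p)\psi_i^*(P) \tag{17}$$
and its derivatives are $O(e^{-\gamma})$, while $\Phi^*$ and its derivatives are $O(e^\gamma)$. Hence $\mathcal E\le C$. ∎

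Carleman's inequality [DS, XI.6] states that $\|\det_2(1+Y)(1+Y)^{-1}\|\le e^{(1+\|Y\|_2^2)/2}$. By (9) the determinant is at least $1$. So Proposition 5 gives, with no smallness assumption,
$$\|\mathcal T_P\|\le C(B,\|g\|_\infty),\qquad \mathcal T_P:=(1+gK_P)^{-1}g. \tag{18}$$
Put $v=v[g]=2\partial_x^2\phi[g]$. Since $\phi_x=\operatorname{tr}\mathcal T_P\partial_xN_P$ and $\partial_x\mathcal T_P=-\mathcal T_P(\partial_xN_P)\mathcal T_P$, we get
$$|v|\le C\mathcal E. \tag{19}$$

## 6. Local limits

We suppress the index on sequences.

**Proposition 6.** *Let $P$ run through a sequence with $t\to\infty$. Let $g$ run through a uniformly bounded sequence in $C_c^\infty(B)$. Along a subsequence, $A\operatorname{diag}(e^{\theta_j})$ tends to a point $A_\infty$ of the Grassmannian, and*
$$(u_A+v)(P+Q)\to u_{A_\infty e^h}(Q)$$
*locally uniformly in $Q\in\mathbb R^3$. Here $h\in\mathbb R^n$ satisfies $|h_j|\le D:=\sup_Q\limsup|\phi(P+Q)|$.*

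*Proof.* We pass to subsequences freely. The limit $A_\infty$ exists by compactness and is totally nonnegative. A superscript $\infty$ denotes its Jost functions. Then $u_A(P+Q)\to u_{A_\infty}(Q)$ and $e^{\theta_i}\psi_i^*(P+Q)\to\psi_i^{*\infty}(Q)$, and similarly for the other Jost functions.

If $|\sigma|\to\infty$, $\lambda\to-\infty$ or $t^{2/3}\lambda\to\infty$, then $v\to0$ by (19), and we take $h=0$. Otherwise we may enlarge the constants so that $P$ lies in zone IV. Then $D<\infty$ by (9) and Proposition 5. We may assume that $\mathcal I_\pm$ are fixed, and that all $\theta_i-\theta_j$ and $\theta_i-\gamma$ converge in $[-\infty,\infty]$.

*Step 1: the limit splits into small blocks.* Call $i$ and $j$ equivalent if $\theta_i-\theta_j$ stays bounded. Every third divided difference of $\theta$ equals $t$, so each class has at most three elements.

Order the classes by the size of $\theta_j$, and take a basis of $L$ adapted to the resulting coordinate filtration. After multiplication by $\operatorname{diag}(e^{\theta_j})$ and normalization, each basis vector tends to a vector supported on a single class, and the limits are independent. So the row space $L_\infty$ of $A_\infty$ is the direct sum of its restrictions to the classes.

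Let $\mathcal J=\{j:\theta_j-\gamma\text{ stays bounded}\}$. This set is a class or is empty.

*Step 2: only $\mathcal J$ contributes.* Suppose $\beta\in L$ is supported where $\theta_j-\gamma\to-\infty$. By (14), the fixed function $\sum_{\mathcal I_-}\beta_i\psi_i(p)$ tends to zero, so it vanishes. Hence the linear map $\beta\mapsto\sum_{\mathcal I_-}\beta_i\psi_i$ on $L$ factors through the remaining coordinates.

Apply this to $\beta_i=e^\gamma\psi_i^*(P+Q)$. The coordinates with $\theta_i-\gamma\to+\infty$ tend to zero. So only indices in $\mathcal J$ survive in the residue term of (17).

In the integral in (17), with $P+Q$ in place of $P$, factor out $e^{-\theta(w;P)}$ and subtract the principal parts at the poles. By (13), after multiplication by $e^\gamma$ the regular part contributes $O(\epsilon)$. The pole $\kappa_j$ contributes $\psi_j(p)\,e^{\theta_j}\psi_j^*(P+Q)$ times a number that is independent of $Q$ and of size
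$$O\bigl(e^{\gamma-\theta(b)}\epsilon/|b-\kappa_j|\bigr)=O(1).$$
If this number does not tend to zero, then $\gamma-\theta(b)=O(1)$ and $|b-\kappa_j|=O(\epsilon)$. These conditions force $j\in\mathcal J$.

The same argument applies to $\Phi^*$. Hence there are smooth functions $f_i,f_l^*$ on $B$ such that
$$e^\gamma\Phi(p;P+Q)\to\sum_{i\in\mathcal J}f_i(p)\psi_i^{*\infty}(Q),\qquad e^{-\gamma}\Phi^*(q;P+Q)\to\sum_{l\in\mathcal J}f_l^*(q)\psi_l^\infty(Q),$$
with all derivatives in $Q$.

*Step 3: the determinant.* By (3), the gradient of $N_P$ is the same bilinear expression in $\Phi^*,\Phi$ that the gradient of $\Omega$ is in $\psi,\psi^*$. Integrating from $0$ to $Q$ gives
$$N_{P+Q}-N_P\to\sum_{i,l\in\mathcal J}\bigl(\Omega_{il}^\infty(Q)-\Omega_{il}^\infty(0)\bigr)f_i\otimes f_l^*$$
in trace norm, with derivatives.

The matrix in this sum is a difference of two projections onto the same subspace of $\mathbb R^{\mathcal J}$. Its columns lie in that subspace and its rows lie in the orthogonal complement. Since $|\mathcal J|\le3$, it has rank at most one. By (18),
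$$e^{\phi(P+Q)}=e^{\phi(P)}\det\bigl(1+\mathcal T_P(N_{P+Q}-N_P)\bigr)\to c_0+\sum_{i,l\in\mathcal J}c_{il}\Omega_{il}^\infty(Q)=:\frac{\hat\tau(Q)}{\tau_{A_\infty}(Q)},$$
with derivatives. The limit lies in $[e^{-D},e^D]$.

*Step 4: the limit is a phase shift.* Write the Plücker vector of $A_\infty$ as $\mathbf w\wedge\mathbf w'$, with $\mathbf w\in\bigwedge^r\mathbb R^{\mathcal J}$ and $\mathbf w'$ supported off $\mathcal J$. By §2, $\tau_{A_\infty}\Omega_{il}^\infty$ is the variation of $\tau_{A_\infty}$ under $e_i\mapsto e_i+\varepsilon e_l$. So $\hat\tau$ is the exponential sum associated with $\hat{\mathbf w}\wedge\mathbf w'$ for some $\hat{\mathbf w}\in\bigwedge^r\mathbb R^{\mathcal J}$.

Let $J\subset\mathcal J$ have $r$ elements. Since $|\mathcal J|\le3$, we can choose a direction $Q$ in which all $\theta_j(Q)$ are distinct and the $r$ largest in $\mathcal J$ are indexed by $J$. In that direction $\mathbf w'$ has a unique dominant term, given by the greedy basis. Letting $Q\to\infty$ shows that either $\hat{\mathbf w}_J=\mathbf w_J=0$, or $\hat{\mathbf w}_J/\mathbf w_J\in[e^{-D},e^D]$.

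We have $r\le1$ or $r\ge|\mathcal J|-1$. In both cases these ratios are realized, up to a common factor, by rescaling the coordinates in $\mathcal J$ by $e^{h_j}$ with $|h_j|\le D$. So $\hat\tau$ is a positive multiple of $\tau_{A_\infty e^h}$. ∎

## 7. Proof of Theorem 1

**Existence and uniqueness.** By Theorem QR, $u=u_A+v$ solves (1) for $t>0$, and every classical solution with the given data equals $u$. It remains to check that $u$ is classical.

The linear KP flow is unitary on $H^m$. For $t\ge0$ it has norm at most $e^{\delta^3t/4}$ on $e^{\delta x}H^m$, because $\operatorname{Re}(\zeta^3-3\eta^2/\zeta)\le\delta^3$ when $\operatorname{Re}\zeta=\delta$. All derivatives of $u_A$ are bounded. So the usual energy method in $H^m\cap e^{\delta x}H^m$ gives a classical solution for a short time, and this solution must be $u$.

For $t\in[t_0,T]$, the function $v$ is smooth by Proposition 3 and bounded by (19). The representations in §5 bound each spatial derivative of $N_P$ in trace norm by $C\langle P\rangle^C\min(1,e^{\delta x})$. In zone I this uses the decay of $\operatorname{Ai}$, in zone II it uses $3t|\lambda|\ge-x$, and in zones III and IV the variable $x$ is bounded below. By (18), $u$ is classical.

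**Part (a).** Integrate (1) once in $x$, for both $u$ and $u_A$, and subtract. This gives
$$\mathcal L\phi=-\tfrac32v^2,\qquad \mathcal L=-4\partial_x\partial_t+\partial_x^4+3\partial_y^2+6u_A\partial_x^2 .$$
Replacing $g$ by $\varepsilon g$ and differentiating at $\varepsilon=0$ shows that $\mathcal L\int g\rho_P=0$. Therefore
$$\tfrac32v^2=-\mathcal L\phi=-\mathcal L\Lambda. \tag{20}$$

Use a partition of unity to write $g=\sum_{j\in\mathbb Z^2}g_j$, with $g_j$ supported in $j+[-1,1]^2$. A translation replaces $A$ by some $Ae^h$, so Proposition 5 holds with the same constants on all these squares. Since $|\det_2(1+Y)|\le e^{\|Y\|_2^2/2}$, we have $\Lambda[f]\le C\|f\|_\infty^2$ for $f$ supported in any one of them.

Let $\Sigma=\sum\|g_j\|_\infty$ and $c_j=\|g_j\|_\infty/\Sigma$. By convexity, for $t\ge\frac12$,
$$0\le\Lambda[g]\le\sum_{c_j>0}c_j\Lambda[g_j/c_j]\le C\Sigma^2\le C\|g\|_W^2. \tag{21}$$
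Testing (20) against a nonnegative bump function proves (a).

**Part (d)** follows from (19) and Proposition 5.

**Part (c).** On a compact subset of a chamber, $\theta_i\ge\theta(z_+)+ct$ for $i\notin\mathcal I_-$. Likewise $\theta_l\le\theta(z_-)-ct$ for $l\notin\mathcal I_+$, and $\theta(z_-)-\theta(z_+)\ge ct$. So the three quantities (16) are $O(e^{-ct})$.

The first three terms of (15) are integrals of rank-one operators. They are therefore $O(e^{-ct})$ in trace norm, together with their $x$-derivatives. We have $\mathsf T\psi_i=g\Psi_i$, so the fourth term contributes the determinant
$$\det\bigl(1-A^T(EA^T)^{-1}E\,S^T\bigr)=\tau_{A(1-S)}/\tau_A .$$
Thus $e^\phi=\tau_{A(1-S)}/\tau_A+O(e^{-ct})$, with two $x$-derivatives. By (9), $e^\phi$ is bounded below here, and (c) follows.

**Part (b).** By translation, Proposition 5 gives $\rho_P(p)\le C(1+(\lambda_p)_+^{1/2})$. Also $\lambda_p\le\lambda-(\xi+2\sigma s)/3t$. Hence, for $t\ge1$,
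$$\rho_P(p)\le C\langle p\rangle^{1/2}\qquad\text{if }\lambda\le2\text{ and }|\sigma|\le t. \tag{22}$$

Call a sequence $P$ with $t\to\infty$ *central* if $\lambda\le1$ and $|\sigma|\le t^{1/3}$ along it. If a sequence has no central subsequence, then $v(P+\cdot)\to0$ locally uniformly, by (19). Along a central sequence, (21) and (22) bound the constant $D$ of Proposition 6 in terms of $A$ and $g$ alone. Since $u_{Ae^h}(P+\cdot)\to u_{A_\infty e^h}$, this proves the first assertion of (b).

For the uniform assertion we use the following lemma.

**Lemma 7.** *Let $P$ be a central sequence, and let $g$ run through a sequence in $C_c^\infty$ with $-M\le g\le M\langle p\rangle^{-3}$. Suppose that, for each bounded set of $Q$, eventually $|g|\rho_{P+Q}\le M\langle p\rangle^{-5/2}$. Then along a subsequence $(u-u_{Ae^h})(P+\cdot)\to0$ in $L^2_{\rm loc}$, for some $h$ with $|h|\le H(A,M)$.*

*Proof.* Let $g^R=\chi(\cdot/R)g$ for a standard cutoff $\chi$. Choose $\bar g\in C_c^\infty$ with $\max(g,0)\le\bar g\le M\langle p\rangle^{-3}$. All expectations below are $\mathbb E_{P+Q}$.

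By (21) and (22), $\mathbb Ee^{2\mathcal F(\bar g)}\le C$. This bounds $\phi[g]$ and $\phi[g^R]$ from above. By (9) they are also bounded from below, and all these bounds are independent of $R$. Moreover,
$$|e^{\phi[g]}-e^{\phi[g^R]}|\le\mathbb E\Bigl[e^{\mathcal F(\bar g)}\min\bigl(1,\mathcal F(|g-g^R|)\bigr)\Bigr]\le C\Bigl(\int|g-g^R|\rho_{P+Q}\Bigr)^{1/2}\le CR^{-1/4}.$$
By the definition of $v$ and by (20), both $v[g]-v[g^R]$ and $v[g]^2-v[g^R]^2$ are therefore $O(R^{-1/4})$ as distributions in $Q$.

By Proposition 6 and a diagonal argument, $v[g^R]\to u_{A_\infty e^{h_R}}-u_{A_\infty}$ for every integer $R$, with $|h_R|\le H$. Let $h$ be a limit point of the $h_R$, and put $v_\infty=u_{A_\infty e^h}-u_{A_\infty}$. Then $v[g]\to v_\infty$ and $v[g]^2\to v_\infty^2$ in distributions. Together these give convergence in $L^2_{\rm loc}$. ∎

Now let $|g|\le M\langle p\rangle^{-3}$. Along central sequences, Lemma 7 applies by (22), after enlarging $M$.

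Along a sequence with no central subsequence, $v[g^R]\to0$ for each $R$. The convex function $\Lambda$ is bounded on balls by (21), so it is Lipschitz on balls. Thus $|\Lambda[g]-\Lambda[g^R]|\le C_M\|g-g^R\|_W\le C_M/R$. By (20), $v[g]\to0$ in $L^2_{\rm loc}$. This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Fix a compact set of velocities in $\mathcal U$, and enlarge it slightly within $\mathcal U$. Choose $\eta>0$ such that $2\eta\le\min(z_+-\kappa_2,\kappa_3-z_-)$ on this set. The cone
$$\mathcal W=\{(\xi,s):\ \xi+(\kappa_1+\kappa_2+\eta)s\ge0,\ \ \xi+(\kappa_3+\kappa_4-\eta)s\ge0\}$$
contains the directions of the two reflected waves in its interior. By the choice of $\eta$,
$$\xi+(w+z)s\ge c|p|\qquad\text{for }p\in\mathcal W,\ w\in[\kappa_1,z_-],\ z\in[z_+,\kappa_4]. \tag{23}$$
We claim that for large $t$,
$$\rho_P(p)\le Ce^{-c|p|}\qquad(p\in\mathcal W). \tag{24}$$

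Use (15) with $q=p$. A sum over $\mathcal I_-$ involves only the $\mathcal I_-$-coordinates of the vector $(\psi_i(p))\in L^\perp$. Since $L$ is fixed, we may replace this vector by a vector of $L^\perp$ with the same $\mathcal I_-$-coordinates and with norm at most $C\max_{\mathcal I_-}e^{\theta(\kappa_i;p)}$. Similarly we replace $(\psi_l^*(p))$ by a vector of $L$ with norm at most $C\max_{\mathcal I_+}e^{-\theta(\kappa_l;p)}$.

For the integrals, suppose $s\ge0$. The case $s\le0$ is symmetric, with the roles of $w$ and $z$ exchanged. Straighten the $w$-contour to the vertical line through $b$. On this line,
$$|e^{-\theta(w;P-p)}|\le e^{-\theta(b;P)+\theta(b;p)-(\operatorname{Im}w/\epsilon)^2}.$$

By (23), $\theta'(z_+;P-p)=-(\xi+2z_+s)\le0$. So $\theta(\,\cdot\,;P-p)$ decreases from $z_+$ to its own local minimum. Move the $z$-contour to the vertex chosen for $P-p$ by the rule of zone IV. Estimate (13) holds for $P-p$, since it uses no bound on $\sigma$ or $\lambda_-$. The new integral and every residue crossed then carry the exponential factor $O(e^{\theta(z_+;P)-\theta(z_+;p)})$.

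The estimates of zone IV, including Lemma 4(ii), now bound each of the four terms of (15) by
$$C\max e^{\theta(w;p)-\theta(z;p)}=C\max e^{-(z-w)(\xi+(w+z)s)},$$
where $w\in[\kappa_1,z_-]$ and $z\in[z_+,\kappa_4]$. By (23), this proves (24).

At $t=0$, the difference $u_0-u_A$ equals minus the two reflected waves, up to an error $O(e^{-c|p|})$. Hence the functions $g_j=\chi(\cdot/j)(u_0-u_A)$ satisfy
$$-M1_{\mathcal W}-M\langle p\rangle^{-3}\le g_j\le M\langle p\rangle^{-3},$$
with $M$ independent of $j$. By (22) and (24), Lemma 7 applies. So the conclusion of Theorem 2 holds for the solutions $u_j$ with data $u_A+g_j$, uniformly in $j$.

By dominated convergence, $\log Z[u_A+g_j]\to\log Z[u_0]$ pointwise and locally boundedly. Thus $u_j\to u$ in distributions. The theorem follows from compactness of $\{|h|\le H\}$ and lower semicontinuity of the $L^2$ norm. ∎
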